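\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\title{Weak sequential completeness under coarse and uniform embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a Banach space which embeds coarsely into a reflexive space, or whose unit ball embeds uniformly into one, is weakly sequentially complete.
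  This answers a question of Kalton.
  In particular, reflexivity is a coarse and a uniform invariant among Banach spaces not containing $\ell_1$.
  The same conclusion holds, in a quantitative form, if the target is a stable metric space, a CAT(0) space, an $L$-embedded Banach space, or a Banach lattice not containing $c_0$.
  The proof combines the double limit property with approximation by means, and yields a version of Mazur's theorem for uniformly continuous maps.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A Banach space is \emph{weakly sequentially complete} if each of its weakly Cauchy sequences converges weakly.
Reflexive spaces have this property.
So do Banach lattices not containing $c_0$ \cite[\S1.c]{LT}, $L$-embedded spaces (by a theorem of Godefroy, see \cite[Ch.~IV]{HWW}), and the stable spaces of Krivine and Maurey \cite{KM} (by a theorem of Guerre and Laprest\'e \cite{GL}).
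These are all linear statements.
Our subject is what remains of them when one is only given a coarse or uniform embedding into a space of one of these kinds.

Reflexivity itself does not survive: Ribe \cite{Ribe} found a reflexive space that is uniformly homeomorphic to a space containing $\ell_1$.
Still, there are restrictions.
Raynaud \cite{Ray} showed that the unit ball of $c_0$ has no uniform embedding into a stable space.
Kalton \cite{Kal07} showed that $c_0$, the James space $J$ and its dual $J^*$ have no coarse embedding into a reflexive space, and that their balls have no uniform one.
He proved the same for every non-reflexive space with the alternating Banach--Saks property, and so for every non-reflexive space of non-trivial type.
Under the stronger hypothesis of a coarse Lipschitz embedding into a reflexive, asymptotically uniformly smooth space, reflexivity is inherited \cite{BKL}.
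Kalton's obstruction, \emph{property $\mathcal Q$}, has been much studied since; see \cite{BSZ,Sua} and the monograph \cite{BL}.

None of the spaces that Kalton excluded in this way is weakly sequentially complete.
The question whether weak sequential completeness is necessary for a coarse embedding into a reflexive space, or for a uniform embedding of the ball, goes back to \cite{Kal07}.
We answer it positively.
More precisely, Theorem~\ref{thm:Main} asserts that $X$ is weakly sequentially complete as soon as $X$ embeds coarsely, or its unit ball embeds uniformly, into one of the following:
\begin{enumerate}
\item a reflexive Banach space, or more generally an $L$-embedded one;
\item a stable metric space;
\item a CAT(0) space;
\item a Banach lattice not containing $c_0$.
\end{enumerate}
Such an $X$ is therefore reflexive unless it contains $\ell_1$, and Ribe's example shows that this exception is needed.

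For the double limit property we follow the treatment of stability by Ben Yaacov and Ibarluc\'ia \cite[\S1]{BI}, which has its roots in Grothendieck \cite{Gro}.
They show that the double limit property amounts to a separately continuous pairing of types, and also to \emph{mean-definability}, where pointwise approximation of a type is improved to uniform approximation by means.
We use the pairing in the target of the embedding, and our argument in its domain resembles the passage to means.

Section~\ref{sec:Interleaved} deals with the pairing.
Separate continuity allows us to approach two types alternately, one step at a time, along a well-founded tree of any height.
For trees of finite height, this kind of rearrangement of limits is found in \cite{KM,Ray}, and it underlies Kalton's interlacing graphs.

In Section~\ref{sec:Concentration} we deduce a concentration inequality for stable metric spaces.
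Only one half of separate continuity is needed, and this half is also available in $L$-embedded spaces and in CAT(0) spaces.
In Section~\ref{sec:Preservation} we check that the inequality passes to Banach spaces through coarse and uniform embeddings.

The main step is in Section~\ref{sec:Means}.
Means with a fixed number of equal weights, as in \cite{Kal07}, give no information about a weakly Cauchy sequence whose spreading model is $\ell_1$.
The means provided by Mazur's theorem are not suitable either, since their weights are known only once all the indices have been chosen.
We need \emph{predictable} means, in which each weight is fixed before the next index is seen.
We construct them in the manner of the repeated averages of Argyros, Mercourakis and Tsarpalias \cite{AMT}.
Theorem~\ref{thm:CloseMeans} then shows that two such means, built alternately, are close in norm.

Section~\ref{sec:WSC} contains the main theorem and its consequences.
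One of them is that a Banach space of non-trivial type which embeds coarsely into a CAT(0) space is superreflexive.
The first spaces with no coarse embedding into any CAT(0) space, including $\ell_p$ for $p>2$, were found by Eskenazis, Mendel and Naor \cite{EMN} using metric cotype.
Our obstruction also applies to some spaces of cotype $2$.
Finally, Section~\ref{sec:Operators} gives an application to non-linear factorisations of linear operators.

\section{The double limit property and interleaved limits}
\label{sec:Interleaved}

Fix once and for all a non-principal ultrafilter $\cU$ on $\bN$.
Let $[\bN]^{<\omega}$ be the set of finite, strictly increasing sequences of natural numbers.
If $s$ is such a sequence, then $s|i$ is its initial segment of length $i$, and $s \cat n$ is the result of appending $n$.
The latter is defined for all large $n$, which is enough for taking limits along $\cU$.

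\begin{dfn}
  \label{dfn:Clock}
  A \emph{clock} is a function $\tau\colon [\bN]^{<\omega} \to [0,1]$ such that $\tau(\emptyset) = 0$, $\tau(s) \leq \tau(s \cat n)$, and every infinite increasing sequence has an initial segment $s$ with $\tau(s) = 1$.

  We let $S_\tau$ consist of those $s$ such that $\tau < 1$ on all proper initial segments of $s$.
  The members of $L_\tau = \{ s \in S_\tau : \tau(s) = 1 \}$ are the \emph{leaves}.
\end{dfn}

If $s \in S_\tau$ is not a leaf, then every $s \cat n$ belongs to $S_\tau$.
The tree $S_\tau$ has no infinite branch, so we may argue by recursion from the leaves to the root.
In this way we attach to each $s \in S_\tau$ an ultrafilter $p_s \in \beta L_\tau$.
For a leaf $s$, it is the principal ultrafilter at $s$.
Otherwise,
\begin{gather}
  \label{eq:Types}
  p_s = \lim_{n \to \cU} p_{s \cat n}.
\end{gather}
By induction, $p_s$ contains the set of leaves that extend $s$.
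We write $p = p_\emptyset$.
For every $N$, then, $p$-almost every leaf $s$ satisfies $\min s \geq N$.

\begin{dfn}
  \label{dfn:Interleaved}
  Let $\tau$ be a clock.
  A \emph{run} starts at the pair $(\emptyset,\emptyset)$ and proceeds as follows.
  At a pair $(s,t) \in S_\tau^2$, it stops if both $s$ and $t$ are leaves.
  If not, we choose an integer larger than all those chosen before, and append it to $s$ if $\tau(s) \leq \tau(t)$, and to $t$ otherwise.

  A pair of leaves is \emph{interleaved} if some run stops there.
\end{dfn}

The sequence being extended is never a leaf, so a run remains in $S_\tau^2$.
Every run stops, since $S_\tau$ has no infinite branch.
In an interleaved pair $(s,t)$ we have $\min s < \min t$.

\begin{exm}
  \label{exm:Kalton}
  Let $\tau(s) = \min(1,|s|/k)$.
  The leaves are the sequences of length $k$, and $(m_i)_{i<k}$, $(n_i)_{i<k}$ are interleaved when $m_0 < n_0 < m_1 < \dots < m_{k-1} < n_{k-1}$.
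  These pairs are edges of Kalton's interlacing graph.
\end{exm}

\begin{lem}
  \label{lem:Run}
  Let $\tau$ be a clock and $V\colon S_\tau^2 \to \bR$ a bounded function.
  Assume that
  \begin{gather}
    \label{eq:Subharmonic}
    V(s,t) \leq \lim_{n \to \cU} V(s \cat n,t),
    \qquad
    V(s,t) \leq \lim_{n \to \cU} V(s,t \cat n),
  \end{gather}
  the first whenever $s$ is not a leaf, and the second whenever $t$ is not a leaf.
  Then for every $N$ and $\varepsilon > 0$ there is an interleaved pair $(s,t)$ with $\min s \geq N$ and $V(s,t) \geq V(\emptyset,\emptyset) - \varepsilon$.
\end{lem}
\begin{proof}
  We construct a run.
  At its $k$th step, $k \geq 1$, $\cU$-almost every choice of the new integer decreases $V$ by at most $2^{-k} \varepsilon$.
  We pick such an integer that exceeds $N$ and all earlier ones.
  The pair at which the run stops is as required.
\end{proof}

A bounded function $\varphi\colon A \times B \to \bR$ has the \emph{double limit property} if $\lim_n \lim_m \varphi(a_n,b_m) = \lim_m \lim_n \varphi(a_n,b_m)$ for all sequences for which both sides exist.
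Let $\overline{\varphi_A} \subseteq \bR^B$ be the pointwise closure of the set of functions $\varphi(a,\cdot)$, and define $\overline{\varphi^B} \subseteq \bR^A$ likewise.

\begin{fct}[{\cite[\S1]{BI}; see also \cite{Gro}}]
  \label{fct:DoubleLimit}
  For a bounded function $\varphi\colon A \times B \to \bR$, the following are equivalent:
  \begin{enumerate}
  \item It has the double limit property.
  \item The function it induces on pairs $\bigl( \varphi(a,\cdot), \varphi(\cdot,b) \bigr)$ has a separately continuous extension to $\overline{\varphi_A} \times \overline{\varphi^B}$.
  \item Each member of $\overline{\varphi_A}$ is a uniform limit of means of functions $\varphi(a,\cdot)$, and similarly for $\overline{\varphi^B}$.
  \end{enumerate}
\end{fct}

Composing with the continuous maps $\beta A \to \overline{\varphi_A}$ and $\beta B \to \overline{\varphi^B}$, we obtain in this case a separately continuous extension $\overline{\varphi}\colon \beta A \times \beta B \to \bR$ of $\varphi$.

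\begin{prp}
  \label{prp:DoubleLimit}
  Let $\tau$ be a clock, and let $\varphi\colon L_\tau^2 \to \bR$ be bounded, with the double limit property.
  Then for every $N$,
  \begin{gather*}
    \lim_{s \to p} \lim_{t \to p} \varphi(s,t)
    \leq \sup \bigl\{ \varphi(s,t) : (s,t) \text{ interleaved}, \ \min s \geq N \bigr\}.
  \end{gather*}
\end{prp}
\begin{proof}
  Let $V(s,t) = \overline{\varphi}(p_s,p_t)$.
  By \eqref{eq:Types} and separate continuity, \eqref{eq:Subharmonic} holds with equality.
  The function $V$ agrees with $\varphi$ on pairs of leaves, and $V(\emptyset,\emptyset)$ is the double limit in the statement.
  Now apply Lemma~\ref{lem:Run}.
\end{proof}

\section{Concentration in a metric space}
\label{sec:Concentration}

Let $M$ be a metric space, $\tau$ a clock, and $f\colon L_\tau \to M$ a map with bounded range.
We shall compare the two quantities
\begin{align*}
  \Delta(f) & = \lim_{s \to p} \lim_{t \to p} d\bigl( f(s),f(t) \bigr), \\
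  \Lambda(f) & = \inf_N \, \sup \bigl\{ d\bigl( f(s),f(t) \bigr) : (s,t) \text{ interleaved}, \ \min s \geq N \bigr\}.
\end{align*}

\begin{dfn}
  \label{dfn:Concentrated}
  We say that $M$ is \emph{$K$-concentrated} if $\Delta(f) \leq K \Lambda(f)$ for every clock $\tau$ and every bounded $f\colon L_\tau \to M$.
  It is \emph{concentrated} if this holds for some $K < \infty$.
\end{dfn}

For the clocks of Example~\ref{exm:Kalton}, this inequality is a variant of property $\mathcal Q$.
Recall that a metric space is \emph{stable} if its distance has the double limit property on bounded sets.

\begin{prp}
  \label{prp:Stable}
  Every stable metric space is $1$-concentrated.
\end{prp}
\begin{proof}
  Apply Proposition~\ref{prp:DoubleLimit} to $\varphi(s,t) = d\bigl( f(s),f(t) \bigr)$.
\end{proof}

Our other targets need not be stable, so there may be no separately continuous pairing of two types.
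We shall instead pair a type with a point that stands in for the second type.
Call an ultrafilter on $M$ \emph{bounded} if it contains a bounded set.
As in \cite{KM}, a \emph{type} on $M$ is a function $h(y) = \lim_{x \to r} d(x,y)$, where $r$ is a bounded ultrafilter.

\begin{dfn}
  \label{dfn:Centre}
  A point $z \in M$ is a \emph{centre} of a bounded ultrafilter $q$ on $M$ if for every type $h$ and every $a \in M$,
  \begin{gather}
    \label{eq:Centre}
    h(z) + d(a,z) \leq \lim_{y \to q} \bigl( h(y) + d(a,y) \bigr).
  \end{gather}
  We say that $M$ \emph{has centres} if every bounded ultrafilter on $M$ has one.
\end{dfn}

Since $d(a,\cdot)$ is itself a type, a centre also satisfies
\begin{gather}
  \label{eq:CentrePoint}
  d(a,z) \leq \lim_{y \to q} d(a,y).
\end{gather}

\begin{thm}
  \label{thm:Centres}
  A metric space that has centres is $4$-concentrated.
\end{thm}
\begin{proof}
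  Let $f\colon L_\tau \to M$ take its values in a closed ball $B$.
  We extend it by recursion to a map $F\colon S_\tau \to B$.
  If $s$ is not a leaf, let $F(s)$ be a centre of the image of $\cU$ under $n \mapsto F(s \cat n)$.
  This point lies in $B$ by \eqref{eq:CentrePoint}.
  For $s,t \in S_\tau$ put
  \begin{gather*}
    h_s(y) = \lim_{u \to p_s} d\bigl( f(u),y \bigr),
    \qquad
    V(s,t) = h_s\bigl( F(t) \bigr) + d\bigl( F(s),F(t) \bigr).
  \end{gather*}
  Each $h_s$ is a type, and $V$ is bounded.

  If $s$ is not a leaf, then $h_s = \lim_{n \to \cU} h_{s \cat n}$ pointwise, by \eqref{eq:Types}.
  Together with \eqref{eq:CentrePoint} for $z = F(s)$ and $a = F(t)$, this gives the first inequality of \eqref{eq:Subharmonic}.
  The second is \eqref{eq:Centre} for $z = F(t)$, $h = h_s$ and $a = F(s)$.

  On pairs of leaves we have $V(s,t) = 2 d\bigl( f(s),f(t) \bigr)$, so $V(\emptyset,\emptyset) \leq 2\Lambda(f)$ by Lemma~\ref{lem:Run}.
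  The triangle inequality through $F(\emptyset)$ now gives
  \begin{gather*}
    \Delta(f) \leq 2 h_\emptyset\bigl( F(\emptyset) \bigr) = 2V(\emptyset,\emptyset) \leq 4 \Lambda(f).
    \qedhere
  \end{gather*}
\end{proof}

All our Banach spaces are real, and $B_Y$ denotes the closed unit ball of $Y$.
A Banach space $Y$ is \emph{$L$-embedded} if $Y^{**} = Y \oplus_1 Y_0$ for some subspace $Y_0$.
Reflexive spaces are those for which $Y_0 = 0$.
Other examples are preduals of von Neumann algebras and $L_1/H^1_0$; see \cite[Ch.~IV]{HWW}.

\begin{lem}
  \label{lem:LEmbedded}
  Every $L$-embedded Banach space has centres.
\end{lem}
\begin{proof}
  Let $q$ be a bounded ultrafilter on $Y$, and write its weak$^*$ limit in $Y^{**}$ as $z + u$, with $z \in Y$ and $u \in Y_0$.
  For $a \in Y$, weak$^*$ lower semi-continuity of the norm gives
  \begin{gather*}
    \lim_{y \to q} \|y - a\| \geq \|z - a + u\| = \|z - a\| + \|u\|.
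  \end{gather*}
  A type $h$ is convex and $1$-Lipschitz.
  By the Hahn--Banach Theorem there is $\xi \in B_{Y^*}$ such that $h(y) \geq h(z) + \xi(y-z)$ for all $y \in Y$.
  Hence
  \begin{gather*}
    \lim_{y \to q} h(y) \geq h(z) + u(\xi) \geq h(z) - \|u\|.
  \end{gather*}
  The sum of the two inequalities is \eqref{eq:Centre}.
\end{proof}

\begin{lem}
  \label{lem:CAT}
  Every complete CAT(0) space has centres.
\end{lem}
\begin{proof}
  Let $q$ be a bounded ultrafilter.
  The bounded, closed, convex sets that belong to $q$ are directed by reverse inclusion.
  We recall the standard argument showing that they have a common point.
  Fix a point $o$, and let $z_C$ be the point of $C$ nearest to $o$.
  If $C' \subseteq C$, then by \cite[Prop.~II.2.4]{BH} and the CAT(0) inequality,
  \begin{gather*}
    d(z_C,z_{C'})^2 \leq d(o,z_{C'})^2 - d(o,z_C)^2.
  \end{gather*}
  The net $d(o,z_C)$ is increasing and bounded, so $(z_C)$ is a Cauchy net.
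  Its limit $z$ lies in every $C$.

  Given a type $h$ and a point $a$, the function $g = h + d(a,\cdot)$ is continuous and convex along geodesics.
  If $c > \lim_q g$, then $\{g \leq c\}$ is bounded, closed and convex, and belongs to $q$.
  Thus $g(z) \leq c$, and \eqref{eq:Centre} follows.
\end{proof}

\section{Preservation under embeddings}
\label{sec:Preservation}

For a map $g$ between metric spaces and $r > 0$, let
\begin{gather*}
  \omega_g(r) = \sup_{d(x,y) \leq r} d\bigl( g(x),g(y) \bigr),
  \qquad
  \rho_g(r) = \inf_{d(x,y) \geq r} d\bigl( g(x),g(y) \bigr).
\end{gather*}
Then $g$ is a \emph{coarse embedding} if $\omega_g$ is finite and $\rho_g(r) \to \infty$ as $r \to \infty$.
It is a \emph{uniform embedding} if $\rho_g$ is strictly positive and $\omega_g(r) \to 0$ as $r \to 0$.
Note that a uniformly continuous map on a bounded convex set is bounded.
The following rescaling argument is modelled on the one used for property $\mathcal Q$ in \cite{Kal07}.

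\begin{lem}
  \label{lem:Transfer}
  Let $X$ be a Banach space, $M$ a $K$-concentrated metric space, and $g\colon B_X \to M$ a bounded map.
  If $K\omega_g(a) < \rho_g(1/4)$ for some $a > 0$, then $X$ is $(1/a)$-concentrated.
\end{lem}
\begin{proof}
  Suppose that $f\colon L_\tau \to X$ is bounded and $\Lambda(f) < a\Delta(f)$.
  Then $\Delta(f) > 0$, and after scaling we may assume that $\Delta(f) = 1/2$.
  There is a leaf $s_0$ such that $\lim_{t \to p} \|f(s_0) - f(t)\| < 1$, and after translating we may assume that $f(s_0) = 0$.
  Thus $f(t) \in B_X$ for $p$-almost every $t$.

  Let $f'$ be the composition of $f$ with the radial retraction onto $B_X$, which is $2$-Lipschitz.
  Since $f' = f$ on a set in $p$, we have $\Delta(f') = 1/2$.
  Also, $\Lambda(f') \leq 2\Lambda(f) < a$.
  It follows that
  \begin{gather*}
    \rho_g(1/4) \leq \Delta(g \circ f') \leq K \Lambda(g \circ f') \leq K \omega_g(a),
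  \end{gather*}
  contrary to the hypothesis.
\end{proof}

\begin{thm}
  \label{thm:Preservation}
  Let $X$ be a Banach space.
  If $X$ embeds coarsely, or $B_X$ embeds uniformly, into a concentrated metric space, then $X$ is concentrated.
\end{thm}
\begin{proof}
  Say that the target is $K$-concentrated.
  A uniform embedding of $B_X$ satisfies the hypothesis of Lemma~\ref{lem:Transfer} for all small $a$.
  If $G$ is a coarse embedding of $X$, choose $R$ such that $\rho_G(R/4) > K\omega_G(1)$, and apply the lemma to $g(x) = G(Rx)$ and $a = 1/R$.
\end{proof}

\begin{cor}
  \label{cor:Lattice}
  A Banach lattice $Y$ that does not contain $c_0$ is concentrated.
\end{cor}
\begin{proof}
  As observed in \cite{Kal07}, the ball $B_Y$ embeds uniformly into a reflexive space.
  We recall the reason.
  Let $Z$ be the $2$-convexification of $Y$ (see \cite[\S1.d]{LT}), with norm $\|u\|_Z = \| u^2 \|_Y^{1/2}$.
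  It has no sublattice isomorphic to $\ell_1$, being $2$-convex, and none isomorphic to $c_0$, since squaring would produce one in $Y$.
  Hence $Z$ is reflexive \cite[\S2.4]{MN}.
  Let $g(y) = \operatorname{sign}(y) |y|^{1/2} \in Z$.
  The scalar inequalities
  \begin{gather*}
    \tfrac12 |u-v|^2 \leq \bigl| u|u| - v|v| \bigr| \leq |u-v| \bigl( |u| + |v| \bigr)
  \end{gather*}
  and the lattice Cauchy--Schwarz inequality give, for $y,y' \in B_Y$,
  \begin{gather*}
    \tfrac12 \|y-y'\|_Y \leq \|g(y) - g(y')\|_Z \leq \bigl( 2\|y-y'\|_Y \bigr)^{1/2}.
  \end{gather*}
  The space $Z$ is concentrated by Lemma~\ref{lem:LEmbedded} and Theorem~\ref{thm:Centres}, so Theorem~\ref{thm:Preservation} applies.
\end{proof}

\section{Predictable means}
\label{sec:Means}

Let $I$ be a non-empty set.
A \emph{hereditary tree} on $I$ is a non-empty set $\cT \subseteq I^{<\omega}$ closed under passing to subsequences.
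It is \emph{well-founded} if no infinite sequence has all its initial segments in $\cT$.
In that case, for $a \in I$, the set $\cT_a = \{ \sigma : a \cat \sigma \in \cT \}$ is either empty or again a well-founded hereditary tree.
The ordinal \emph{rank} is defined by
\begin{gather*}
  \rk \cT = \sup \, \{ \rk \cT_a + 1 : \cT_a \neq \emptyset \}.
\end{gather*}
Since $(\cT \cup \cT')_a = \cT_a \cup \cT'_a$, an induction shows that the rank of a finite union of such trees is the maximum of their ranks.

\begin{dfn}
  \label{dfn:PredictableMean}
  A \emph{predictable mean} on $I$ is a function $w\colon I^{<\omega} \to [0,1]$ such that, for every $\mathbf a = (a_i) \in I^\bN$, the weights
  \begin{gather*}
    w_i(\mathbf a) = w(a_0,\dots,a_{i-1})
  \end{gather*}
  vanish for all large $i$ and have sum $1$.
\end{dfn}

The point is that the weight of $a_i$ depends only on the terms that precede it.
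The next lemma is a predictable counterpart of Pt\'ak's lemma on convex means \cite{Ptak}.
The recursion in its proof follows that of repeated averages \cite{AMT}.

\begin{lem}
  \label{lem:PredictableMean}
  Let $\cT$ be a well-founded hereditary tree on $I$, and let $\varepsilon > 0$.
  There is a predictable mean $w$ such that for every $\mathbf a \in I^\bN$ and every finite $F \subseteq \bN$,
  \begin{gather*}
    (a_i : i \in F) \in \cT
    \quad \Longrightarrow \quad
    \sum_{i \in F} w_i(\mathbf a) \leq \varepsilon.
  \end{gather*}
\end{lem}
\begin{proof}
  We argue by induction on $\rk \cT$, for all $\varepsilon$ at once.
  In rank zero we have $\cT = \{\emptyset\}$, and we may take $w(\emptyset) = 1$ and $w = 0$ elsewhere.

  Assume that the rank is positive, and fix an integer $k \geq 2/\varepsilon$.
  For each finite $E \subseteq I$, the tree $\cT_E = \{\emptyset\} \cup \bigcup_{a \in E} \cT_a$ has smaller rank than $\cT$.
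  Let $w^E$ be a predictable mean for $\cT_E$ and $\varepsilon/2$.

  Given $\mathbf a$, we define indices $0 = i_0 < i_1 < \dots < i_k$.
  Once $i_j$ is known, let $E_j = \{a_i : i < i_j\}$, and let $i_{j+1}$ be least such that
  \begin{gather*}
    \sum_{i_j \leq i < i_{j+1}} w^{E_j}(a_{i_j},\dots,a_{i-1}) = 1.
  \end{gather*}
  For $i$ in the $j$th block $[i_j,i_{j+1})$, let $w_i(\mathbf a) = \frac1k w^{E_j}(a_{i_j},\dots,a_{i-1})$.
  For $i \geq i_k$, let $w_i(\mathbf a) = 0$.
  The terms $a_0,\dots,a_{i-1}$ determine those $i_j$ that are at most $i$, together with the corresponding sets $E_j$.
  They therefore determine $w_i(\mathbf a)$.
  Each block has total weight $1/k$, so we have defined a predictable mean.

  Now let $(a_i : i \in F) \in \cT$.
  We may assume that $F$ is non-empty and that its least element $e$ lies in one of the blocks.
  That block contributes at most $1/k \leq \varepsilon/2$ to the sum over $F$, and earlier blocks contribute nothing.
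  If the $j$th block is a later one, then $a_e \in E_j$.
  Since $\cT$ is hereditary,
  \begin{gather*}
    \bigl( a_i : i \in F \cap [i_j,i_{j+1}) \bigr) \in \cT_{a_e} \subseteq \cT_{E_j}.
  \end{gather*}
  By the choice of $w^{E_j}$, this block contributes at most $\varepsilon/(2k)$.
  The total is at most $\varepsilon$.
\end{proof}

Let $\mathbf x = (x_n)$ be a bounded sequence in a Banach space $X$.
Its \emph{weak oscillation} is
\begin{gather*}
  \delta(\mathbf x) = \sup_{\xi \in B_{X^*}} \Bigl( \limsup_n \xi(x_n) - \liminf_n \xi(x_n) \Bigr),
\end{gather*}
so $\mathbf x$ is weakly Cauchy exactly when $\delta(\mathbf x) = 0$.
Given a clock $\tau$ and a leaf $s = (m_0,\dots,m_{k-1})$, we form the mean
\begin{gather*}
  \mathbf x_\tau(s) = \sum_{i<k} \bigl( \tau(s|i+1) - \tau(s|i) \bigr) \, x_{m_i} \in \co \{ x_{m_0},\dots,x_{m_{k-1}} \}.
\end{gather*}
This defines a bounded map $\mathbf x_\tau\colon L_\tau \to X$.

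\begin{thm}
  \label{thm:CloseMeans}
  For every bounded sequence $\mathbf x$ in a Banach space $X$ there is a clock $\tau$ such that $\Lambda(\mathbf x_\tau) \leq \delta(\mathbf x)$.
\end{thm}
\begin{proof}
  Write $\delta = \delta(\mathbf x)$ and $R = \sup_{m,n} \|x_m - x_n\|$, and let $I = \{ (m,n) \in \bN^2 : m < n \}$.
  For $r \in \bN$ and $(m,n) \in I$, consider the weak$^*$ compact set
  \begin{gather*}
    D_r(m,n) = \Bigl\{ \xi \in B_{X^*} : \max_{m < l \leq n} |\xi(x_m - x_l)| \geq \delta + 2^{-r} \Bigr\}.
  \end{gather*}
  Let $\cT^r$ consist of the finite sequences $\bigl( (m_i,n_i) : i < k \bigr)$ in $I$ such that $m_0 < \dots < m_{k-1}$ and some $\xi \in B_{X^*}$ lies in every $D_r(m_i,n_i)$.
  This is a hereditary tree.
  If it had an infinite branch, compactness would give one $\xi \in B_{X^*}$ and indices $l_i > m_i \to \infty$ with $|\xi(x_{m_i} - x_{l_i})| \geq \delta + 2^{-r}$ for all $i$.
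  This contradicts the definition of $\delta$, so $\cT^r$ is well-founded.
  Let $w^r$ be the predictable mean given by Lemma~\ref{lem:PredictableMean} for $\cT^r$ and $\varepsilon = 2^{-r}$.

  Define $\tau(\emptyset) = 0$ and
  \begin{gather*}
    \tau(m_0,\dots,m_{k-1}) = \sum_{i<k} w^{m_0} \bigl( (m_0,m_1),(m_1,m_2),\dots,(m_{i-1},m_i) \bigr),
  \end{gather*}
  the term for $i = 0$ being $w^{m_0}(\emptyset)$.
  Along an infinite increasing sequence $(m_i)$, these are the partial sums of the weights that $w^{m_0}$ gives to the sequence $a_i = (m_i,m_{i+1})$.
  Hence $\tau$ is a clock.

  Let $s = (m_0,\dots,m_{k-1})$ and $t = (n_0,\dots,n_{\ell-1})$ be an interleaved pair.
  Choose an integer $m_k = n_\ell$ larger than all their entries.
  The intervals
  \begin{gather*}
    A_i = \bigl[ \tau(s|i), \tau(s|i+1) \bigr) \quad (i<k),
    \qquad
    B_j = \bigl[ \tau(t|j), \tau(t|j+1) \bigr) \quad (j<\ell),
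  \end{gather*}
  some of which may be empty, form two partitions of $[0,1)$.
  Denoting length by $|\cdot|$, we have
  \begin{gather}
    \label{eq:Coupling}
    \mathbf x_\tau(s) - \mathbf x_\tau(t) = \sum_{i,j} |A_i \cap B_j| \, (x_{m_i} - x_{n_j}).
  \end{gather}
  We claim that
  \begin{gather}
    \label{eq:Between}
    A_i \cap B_j \neq \emptyset
    \quad \Longrightarrow \quad
    m_i < n_j < m_{i+1} \ \text{ or } \ n_j < m_i < n_{j+1}.
  \end{gather}
  The entries of $s$ and $t$ are all distinct, and the run chose them in increasing order.
  If the conclusion fails, then either $m_{i+1} < n_j$ or $n_{j+1} < m_i$.
  In the first case $i+1 < k$, and when $m_{i+1}$ was appended the run stood at $(s|i+1,t|j')$ for some $j' \leq j$.
  The rule of Definition~\ref{dfn:Interleaved} gives $\tau(s|i+1) \leq \tau(t|j') \leq \tau(t|j)$, so $A_i$ and $B_j$ are disjoint.
  In the second case the same reasoning gives $\tau(t|j+1) \leq \tau(s|i)$, and again they are disjoint.
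  This proves the claim.

  Fix $\xi \in B_{X^*}$, and let
  \begin{gather*}
    F = \{ i < k : \xi \in D_{m_0}(m_i,m_{i+1}) \},
    \qquad
    G = \{ j < \ell : \xi \in D_{n_0}(n_j,n_{j+1}) \}.
  \end{gather*}
  The sequence $\bigl( (m_i,m_{i+1}) : i \in F \bigr)$ belongs to $\cT^{m_0}$.
  Extend $(m_i)_{i \leq k}$ to an infinite increasing sequence in any way.
  Then $|A_i|$ is the weight that $w^{m_0}$ gives to $(m_i,m_{i+1})$, so $\sum_{i \in F} |A_i| \leq 2^{-m_0}$.
  Likewise, $\sum_{j \in G} |B_j| \leq 2^{-n_0} \leq 2^{-m_0}$.
  If $i \notin F$, $j \notin G$ and $A_i$ meets $B_j$, then \eqref{eq:Between} shows that $|\xi(x_{m_i} - x_{n_j})| \leq \delta + 2^{-m_0}$.
  We bound the remaining terms of \eqref{eq:Coupling} using $R$, and take the supremum over $\xi$, to obtain
  \begin{gather*}
    \| \mathbf x_\tau(s) - \mathbf x_\tau(t) \| \leq \delta + (1 + 2R) \, 2^{-m_0}.
  \end{gather*}
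  Since $m_0 = \min s$, it follows that $\Lambda(\mathbf x_\tau) \leq \delta$.
\end{proof}

A \emph{convex block sequence} of $(x_n)$ is a sequence $y_k \in \co \{ x_n : n \in E_k \}$, where the $E_k \subseteq \bN$ are finite and $\max E_k < \min E_{k+1}$.
By Mazur's theorem, a weakly convergent sequence has a norm convergent convex block sequence.
Here is a non-linear version.

\begin{cor}
  \label{cor:Mazur}
  Let $(x_n)$ be a weakly Cauchy sequence in a Banach space, and let $g$ be a uniformly continuous map from $\co \{ x_n : n \in \bN \}$ into a concentrated metric space.
  Then there is a convex block sequence $(y_k)$ of $(x_n)$ such that $\bigl( g(y_k) \bigr)$ is a Cauchy sequence.
\end{cor}
\begin{proof}
  Let $\tau$ be given by Theorem~\ref{thm:CloseMeans}, and let $f = g \circ \mathbf x_\tau$.
  Then $f$ is bounded and $\Lambda(f) = 0$ by uniform continuity, so $\Delta(f) = 0$.
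  We may therefore choose leaves $s_k$ with $\max s_k < \min s_{k+1}$ and $\lim_{t \to p} d\bigl( f(s_k),f(t) \bigr) < 2^{-k}$.
  By the triangle inequality, $y_k = \mathbf x_\tau(s_k)$ satisfies $d\bigl( g(y_k),g(y_l) \bigr) \leq 2^{-k} + 2^{-l}$.
\end{proof}

\begin{rmk}
  By Rosenthal's theorem \cite{Ros}, every bounded sequence has a subsequence that is either weakly Cauchy or equivalent to the unit vector basis of $\ell_1$.
  In the second case the conclusion of Corollary~\ref{cor:Mazur} fails, even for maps into $\ell_2$.
  Indeed, the uniformly continuous map $\sum \lambda_n x_n \mapsto (\sqrt{\lambda_n})_n$ sends every convex block sequence to an orthonormal sequence.
\end{rmk}

\section{Weak sequential completeness}
\label{sec:WSC}

\begin{prp}
  \label{prp:Quantitative}
  Let $X$ be a $K$-concentrated Banach space, $\mathbf x$ a bounded sequence in $X$, and $v \in X^{**}$ a weak$^*$ cluster point of $\mathbf x$.
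  Then $\dist(v,X) \leq (K+1) \, \delta(\mathbf x)$.
\end{prp}
\begin{proof}
  Let $\tau$ be given by Theorem~\ref{thm:CloseMeans}, and let $u \in X^{**}$ be the weak$^*$ limit of $\mathbf x_\tau$ along $p$.
  By weak$^*$ lower semi-continuity of the norm,
  \begin{gather*}
    \dist(u,X) \leq \lim_{s \to p} \| \mathbf x_\tau(s) - u \| \leq \Delta(\mathbf x_\tau) \leq K \Lambda(\mathbf x_\tau) \leq K \delta(\mathbf x).
  \end{gather*}
  For each $N$, we have $\mathbf x_\tau(t) \in \co \{ x_n : n \geq N \}$ for $p$-almost every $t$.
  Thus, for $\xi \in B_{X^*}$, both $u(\xi)$ and $v(\xi)$ lie between $\liminf \xi(x_n)$ and $\limsup \xi(x_n)$.
  Hence $\|u - v\| \leq \delta(\mathbf x)$, and the result follows.
\end{proof}

\begin{thm}
  \label{thm:Main}
  Let $M$ be a reflexive Banach space, an $L$-embedded Banach space, a stable metric space, a CAT(0) space, or a Banach lattice not containing $c_0$.
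  Let $X$ be a Banach space, and assume that $X$ embeds coarsely into $M$, or that $B_X$ embeds uniformly into $M$.

  Then $X$ is weakly sequentially complete.
  Moreover, there is a constant $C$ such that for every bounded sequence $\mathbf x$ in $X$ and every weak$^*$ cluster point $v \in X^{**}$ of $\mathbf x$,
  \begin{gather}
    \label{eq:Quantitative}
    \dist(v,X) \leq C \, \delta(\mathbf x).
  \end{gather}
\end{thm}
\begin{proof}
  A CAT(0) space may be replaced by its completion.
  Then $M$ is concentrated in all cases, by Proposition~\ref{prp:Stable}, by Theorem~\ref{thm:Centres} together with Lemmas~\ref{lem:LEmbedded} and~\ref{lem:CAT}, or by Corollary~\ref{cor:Lattice}.
  By Theorem~\ref{thm:Preservation}, so is $X$, and Proposition~\ref{prp:Quantitative} gives \eqref{eq:Quantitative}.
  If $\mathbf x$ is weakly Cauchy, it has a weak$^*$ limit $v \in X^{**}$, and \eqref{eq:Quantitative} says that $v \in X$.
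\end{proof}

Inequality \eqref{eq:Quantitative} is the quantitative form of weak sequential completeness studied by Kalenda, Pfitzner and Spurn\'y \cite{KPS}.
They prove it for $L$-embedded spaces, and show that it is strictly stronger than weak sequential completeness.

\begin{cor}
  \label{cor:Reflexive}
  For a Banach space $X$ not containing $\ell_1$, the following are equivalent:
  \begin{enumerate}
  \item The space $X$ is reflexive.
  \item The space $X$ embeds coarsely into a reflexive space.
  \item The ball $B_X$ embeds uniformly into a reflexive space.
  \item The space $X$ is concentrated.
  \end{enumerate}
\end{cor}
\begin{proof}
  The first condition clearly implies the second and the third.
  Each of these implies the fourth, as in the proof of Theorem~\ref{thm:Main}.
  Assume the fourth.
  By Rosenthal's theorem, every bounded sequence in $X$ has a weakly Cauchy subsequence, which converges weakly by Proposition~\ref{prp:Quantitative}.
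  Thus $X$ is reflexive, by the Eberlein--\v{S}mulian Theorem.
\end{proof}

This applies to all spaces with separable dual and to all quasi-reflexive spaces.
For example, a space with separable dual that is uniformly homeomorphic to a reflexive space is itself reflexive.
Since a space with the alternating Banach--Saks property does not contain $\ell_1$, the corollary also includes the results of \cite{Kal07} listed in the introduction.

\begin{cor}
  \label{cor:Superreflexive}
  Let $X$ be a Banach space of non-trivial type.
  If $X$ embeds coarsely, or $B_X$ embeds uniformly, into a CAT(0) space, then $X$ is superreflexive.
\end{cor}
\begin{proof}
  Let $g$ be the embedding and $M$ its target.
  The ultralimit $M^\cU$ based at $g(0)$ is a CAT(0) space \cite[Cor.~II.3.10]{BH}.
  Represent each point of the ultrapower $X^\cU$ by a sequence of vectors of the same norm, and apply $g$ to each coordinate.
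  This defines a map $g'$ from $X^\cU$, or from its ball, into $M^\cU$.
  It satisfies $\omega_{g'}(r) \leq \omega_g(2r)$ and $\rho_{g'}(r) \geq \rho_g(r/2)$, so it is an embedding of the same kind as $g$.
  Hence $X^\cU$ is concentrated.
  Having non-trivial type, it does not contain $\ell_1$.
  By Corollary~\ref{cor:Reflexive} it is reflexive, which means that $X$ is superreflexive.
\end{proof}

\begin{exm}
  James's non-reflexive space of type $2$ \cite{Jam} has no coarse embedding into a CAT(0) space.
  Neither does $J^*$, which is non-reflexive and does not contain $\ell_1$, although it has cotype $2$ by a theorem of Pisier \cite{Pis}.
  The unit balls of these spaces have no uniform embedding into a CAT(0) space.
\end{exm}

\begin{rmk}
  In Theorem~\ref{thm:Main} one cannot take for $M$ an arbitrary weakly sequentially complete space.
  The Lipschitz-free space over $(c_0,\|\cdot\|^{1/2})$ has the Schur property \cite{Kal04}, and it contains $c_0$ both coarsely and uniformly.
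  The same example shows that weak sequential completeness does not suffice for a coarse embedding into a reflexive space.
  Nor can one take an arbitrary separable dual, since Sari \cite{Sari} has constructed one into which $c_0$ embeds coarsely.
\end{rmk}

\section{A remark on linear operators}
\label{sec:Operators}

Corollary~\ref{cor:Mazur} does not require an embedding, and so it also gives information about operators.
Say that a bounded linear operator $T\colon X \to Z$ \emph{factors uniformly} through a metric space $M$ if $T|_{B_X} = h \circ g$, where $g\colon B_X \to M$ and $h\colon g(B_X) \to Z$ are uniformly continuous.
By \cite{DFJP}, every weakly compact operator factors linearly, and hence uniformly, through a reflexive space.
The converse fails for the identity of $\ell_1$, which factors uniformly through $\ell_2$ by the Mazur map.

\begin{thm}
  Let $T\colon X \to Z$ be a bounded linear operator that factors uniformly through a concentrated metric space.
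  Then $T$ sends weakly Cauchy sequences to weakly convergent ones.
\end{thm}
\begin{proof}
  Let $g$ and $h$ be as above, and let $(x_n)$ be a weakly Cauchy sequence, which we may assume to lie in $B_X$.
  By Corollary~\ref{cor:Mazur}, it has a convex block sequence $(y_k)$ such that $\bigl( g(y_k) \bigr)$ is Cauchy.
  Then $Ty_k = h\bigl( g(y_k) \bigr)$ converges in norm to some $z \in Z$.
  For every $\zeta \in Z^*$ we have $\lim_n \zeta(Tx_n) = \lim_k \zeta(Ty_k) = \zeta(z)$.
\end{proof}

Together with Rosenthal's theorem, this gives the following.

\begin{cor}
  Let $X$ be a Banach space not containing $\ell_1$.
  A bounded linear operator on $X$ factors uniformly through a reflexive space if and only if it is weakly compact, and so if and only if it factors linearly through a reflexive space.
\end{cor}

\end{document}
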